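\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\title{Cohomology of symmetric groups and spaces of packings by equal balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Proof}{\noindent{\bf Proof. }}
\newcommand{\Qed}{\hfill$\square$\medskip}
\newcommand{\Remark}{\medskip\noindent{\bf Remark. }}
\newcommand{\Example}{\medskip\noindent{\bf Example. }}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Sp}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inr}{\operatorname{inr}}

\begin{document}
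\maketitle

\begin{abstract}
Every cohomology class of the symmetric group $\Sigma_N$ defines a class on the space of packings of a manifold by $N$ unlabelled balls of radius $\e$. Gromov asked which of these classes survive at a given radius, and how their number behaves when $\e$ is a power of $N$.

We answer this question for mod $2$ cohomology. For a closed connected Riemannian $n$-manifold and $\e=N^{-\alpha}$ with $\alpha>1/n$, the binary logarithm of the surviving rank is asymptotic to $\varphi(\alpha)(\log_2N)^n$. Here $\varphi(\alpha)$ is the volume of the part of the cube $[0,\alpha]^n$ on which the coordinates sum to at most $1$. For packings of a Euclidean ball we find the radius at which each class dies. It is determined up to a constant factor for the classes dual to iterated Araki--Kudo operations, and up to a factor $O((\log N)^{1-1/n})$ for all classes.

Finally, in the plane we determine this radius up to an absolute constant for every class.

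\medskip
2020 Math. Subj. Class. 55R80, 52C17, 53C23, 20J06
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a compact Riemannian manifold of dimension $n$, and let $C_N(X)$ be the space of its $N$-element subsets. A packing by $N$ unlabelled balls of radius $\e$ is a subset whose points are at mutual distances at least $2\e$. The packings form a subspace $P_N(X,\e)\subset C_N(X)$. The tautological $N$-sheeted covering gives a homomorphism
$$\kappa^*:H^*(\Sigma_N)\longrightarrow H^*(P_N(X,\e)).$$
In \cite[Section 1, M]{Gr17} Gromov asked how the kernel of $\kappa^*$, with coefficients in $\mathbb F_p$, depends on $\e$. He also asked for its asymptotic behaviour when $N\to\infty$ and $\e$ is a constant times a power of $N$. The purpose of this paper is to answer these questions for $p=2$.

The two ends of the range are understood. There are no packings when $\e$ is much larger than $N^{-1/n}$. By the Morse theory of Baryshnikov, Bubenik and Kahle \cite{BBK}, the packings in a box have the homotopy type of the whole configuration space when $\e$ is much smaller than $N^{-1}$. Between these ends, Alpert \cite{A} studied which classes of the ordered configuration space survive on packings of a disc. Much is known about discs in a strip \cite{AKM,AM}, and about the homology of hard squares in a fixed degree \cite{GKW}. The classes that concern us have degree up to $(n-1)N$, and they die throughout the intermediate range.

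The mod $2$ homology of the symmetric groups has a basis of square-free monomials in classes $x_Q$, where $Q=(Q_0,Q_1,\ldots)$ records how many times each Araki--Kudo operation is applied to a point. The number that governs $x_Q$ in dimension $n$ is
$$\rho(Q)=\prod_{i=0}^{n-1}2^{-Q_i/(n-i)} .$$
Theorem \ref{ball} shows that $x_Q$ is carried by packings of the unit ball up to a radius comparable to $\rho(Q)$, and no further. For a monomial in the $x_Q$, and hence for any cohomology class, it gives upper and lower bounds whose ratio is $O((\log N)^{1-1/n})$.

This is enough to settle the asymptotic question on every closed connected manifold. Theorem \ref{weyl} states that, for $\e=N^{-\alpha}$ and $\alpha>1/n$,
$$\log_2\operatorname{rank}\kappa^*\ \sim\ \frac{(\log_2N)^n}{n!}\sum_{j=0}^n(-1)^j\binom nj\max(1-j\alpha,0)^n .$$
The right side depends on $X$ only through its dimension. It changes its analytic form at $\alpha=\frac1{n-1},\ldots,\frac12,1$.

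The closest earlier work is Guth's study \cite{Gu} of minimax volumes of Steenrod squares on spaces of $k$-cycles, which prompted Gromov's questions. Guth's upper bounds can be written as $2^{\sum Q_i}\rho(Q)^k$, so the shape of our answer can be guessed from them. Two of our tools come from that paper. Our vanishing theorem adapts its bend-and-cancel construction. Our families of packings come from cutting a convex body repeatedly by hyperplanes whose normals run over spheres, as in \cite{Gu} and in Gromov's proof of the waist inequality \cite{Gr03}.

Guth's lower bounds lose an arbitrarily small power. We need an estimate without such a loss, and we need it for every piece of the partition and every value of the parameters. We obtain it in two steps. First, the spheres of normals are rotated from one round of cuts to the next according to a fixed schedule. This bounds the total area of the cuts, so that some piece is thick. Then the positions of the hyperplanes are chosen by backward induction, which makes all pieces thick.

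Finally, in the last section we treat the plane by a different construction, in which small wheels of discs ride inside large ones. It removes the logarithmic factor for all classes (Theorem \ref{plane}). For $n\ge3$ we do not know whether that factor is necessary, and we do not treat odd primes.

\Remark Throughout, $n\ge2$, homology and cohomology have coefficients in $\mathbb F_2$, logarithms are binary, and $\N=\{0,1,2,\ldots\}$. We write $B$ for the closed unit ball of $\R^n$. The letters $c,C$ denote positive constants depending only on $n$, and on $X$ when it occurs. They may change from line to line. We write $\kappa$ for the classifying map of the tautological covering over any space of configurations.

\section{Antipodal trees and homology of symmetric groups}

The space $\bigoplus_NH_*(\Sigma_N)$ is a commutative algebra with Araki--Kudo operations $q_0,q_1,\ldots$. We recall their geometric description. A finite covering of a closed manifold represents a homology class of a symmetric group. The product of two such classes is represented over the product of the manifolds, with fibre the disjoint union of the two fibres. If $a$ is represented over $M$, then $q_ia$ is represented in the same way over
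$$(\Sp^i\times M\times M)\,/\,(u,p,p')\sim(-u,p',p).$$
In particular, $q_0a=a^2$. Let $x$ be the generator of $H_0(\Sigma_1)$.

\begin{defin} An index is a finitely supported sequence $Q=(Q_0,Q_1,\ldots)$ in $\N$. We put
$$|Q|=\sum Q_i,\qquad D_l(Q)=2^{Q_0+\cdots+Q_{l-1}},\qquad x_Q=q_0^{Q_0}q_1^{Q_1}q_2^{Q_2}\cdots x .$$
For a finite set $S$ of indices we put $x_S=\prod_{Q\in S}x_Q$ and $D_l(S)=\sum_{Q\in S}D_l(Q)$. The weight of $S$ is $\sum_{Q\in S}2^{|Q|}$.
\end{defin}

We identify $\N^n$ with the set of indices such that $Q_i=0$ for $i\ge n$. The next theorem is usually stated by saying that the $x_Q$ with $Q_0=0$ are polynomial generators. Our form follows by writing the exponents in binary.

\begin{theorem}[Nakaoka \cite{Na}, Cohen {\cite[Chapter III]{CLM}}]\label{basis}
The classes $x_S$ with $S$ of weight $N$ form a basis of $H_*(\Sigma_N)$. The map $\kappa_*:H_*(C_N(\R^n))\to H_*(\Sigma_N)$ is injective, and its image is spanned by the $x_S$ with $S\subset\N^n$.
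\end{theorem}

We denote by $\gamma_S$ the elements of the dual basis of $H^*(\Sigma_N)$. We now describe manifolds representing the $x_Q$. For a list $I=(i_1,\ldots,i_k)$ put $\Pi(I)=\Sp^{i_1}\times\cdots\times\Sp^{i_k}$.

\begin{defin} For $k=0$ the only antipodal tree is the one-point set $\Pi(I)$. For $k>0$ an antipodal tree is a subset of $\Pi(I)$ of the form
$$(\{u\}\times t')\cup(\{-u\}\times t''),$$
where $u\in\Sp^{i_1}$ and $t',t''$ are antipodal trees in $\Pi(i_2,\ldots,i_k)$.
\end{defin}

The elements of an antipodal tree are the leaves of a binary tree of depth $k$. Each internal vertex at depth $j-1$ carries a direction $\pm u\in\Sp^{i_j}$, and we call $i_j$ the type of this vertex. The antipodal trees form a closed manifold $E(I)\subset C_{2^k}(\Pi(I))$, whose tautological covering represents $q_{i_1}\cdots q_{i_k}x$.

For an index $Q$ we write $\Pi(Q)$ and $E(Q)$ for the spaces attached to the list of $Q_0$ zeros, followed by $Q_1$ ones, and so on. A tree in $E(Q)$ has $2^{|Q|}-D_l(Q)$ internal vertices of type at least $l$. So for $S$ of weight $N$,
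\begin{equation}\label{degree}\deg x_S=\sum_{l\ge1}\bigl(N-D_l(S)\bigr).\end{equation}

\begin{defin} A continuous map $y$ from $\Pi(I)$ to a metric space is $\delta$-separating if $\dist(y(u),y(u'))\ge\delta$ whenever, for some $j$,
$$u_1=u_1',\ \ldots,\ u_{j-1}=u_{j-1}',\qquad u_j=-u_j' .$$
A class in $H_*(\Sigma_N)$ is carried by $P_N(X,\e)$ if it lies in $\kappa_*H_*(P_N(X,\e))$.
\end{defin}

\begin{lemma}\label{carry} Let $S$ have weight $N$. Suppose that there are $2\e$-separating maps $y_Q:\Pi(Q)\to X$, for $Q\in S$, whose images are at mutual distances at least $2\e$. Then $x_S$ is carried by $P_N(X,\e)$.
\end{lemma}

\Proof Any two leaves of an antipodal tree are related as in the last definition. So $(t_Q)\mapsto\bigcup y_Q(t_Q)$ maps $\prod_{Q\in S}E(Q)$ to $P_N(X,\e)$. It pulls the tautological covering back to the covering that represents $x_S$. \Qed

\section{Fox--Neuwirth cycles}

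Let $\pi_l$ be the projection of $\R^m$ to its first $l$ coordinates. A finite set $z\subset\R^m$ determines a pruned planar tree with $m$ levels. Its vertices at level $l$ are the points of $\pi_lz$, the parent of a vertex is its projection, and the children of a vertex are ordered by their last coordinate. The sets with a given tree $T$ form the Fox--Neuwirth cell of $T$, whose dimension is the number of edges of $T$. See \cite{FN}, and \cite[Section 6]{Ba} for the description by pruned trees.

These cells, together with a point at infinity, form a cell decomposition of the one-point compactification of $C_N(\R^m)$. The mod $2$ boundary of a cell is computed as follows \cite{Fu,V,GS}. One takes two adjacent vertices with a common parent, at a level less than $m$, merges them, and shuffles their two lists of children. One then sums over all such pairs and all shuffles.

Let $T_Q$ be the tree in which every vertex at level $l$ has $2^{Q_l}$ children. Let $T_S$ be obtained from the $T_Q$, $Q\in S$, by identifying their roots. Let $Z_S$ be the sum of the cells of all distinct planar trees obtained by permuting the branches at the root of $T_S$. These chains appear in \cite{Fu,V,GS}. We include a proof of the fact about them that we need.

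\begin{lemma}\label{dual} Let $S$ have weight $N$ and let $m\ge\deg x_S+2$. Then $Z_S$ is a cycle, and it is Poincar\'e dual to $\kappa^*\gamma_S\in H^*(C_N(\R^m))$.
\end{lemma}

\Proof Suppose that the two merged vertices carry equal subtrees. Then all their children carry equal subtrees, and the same cell appears $\binom{2k}{k}$ times for some $k\ge1$. This number is even. Unequal subtrees occur only at level $1$, and their contribution cancels with that of the tree in which they are interchanged. So $Z_S$ is a cycle. By (\ref{degree}) its codimension is $\deg x_S$.

The ordered configuration space of $\R^m$ is $(m-2)$-connected, so $\kappa^*$ is an isomorphism in this degree. It remains to evaluate the dual of $Z_S$ on each $x_{S'}$ of the same weight and degree.

Regard $\Sp^i$ as the unit sphere in the first $i+1$ coordinates. Represent $x_{S'}$ as in Lemma \ref{carry}, using the maps $y(u)=\sum_j4^{-j}u_j$, translated far apart along the first axis for the different $Q\in S'$. Two leaves that diverge at a vertex of type less than $l$ have different images under $\pi_l$. So every configuration $z$ in this family satisfies $|\pi_lz|\ge D_l(S')$. On the support of $Z_S$ we have $|\pi_lz|\le D_l(S)$.

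By (\ref{degree}), at a common point $z$ all these inequalities are equalities. Hence $z$ lies in an open cell of $Z_S$, and its tree is $T_{S'}$ up to the order of the branches at the root. The branches of $T_S$ determine $S$, by uniqueness of binary expansions. So there is no common point unless $S'=S$.

Let $S'=S$. The equalities say that, for each internal vertex of type $i$, all the leaves descending from it have the same first $i$ coordinates. Equivalently, for each such vertex, the barycentres of the two groups of leaves descending from its children have the same first $i$ coordinates. Near a solution, these linear equations define the cell of $Z_S$. The difference of the two barycentres is $2\cdot4^{-j}u$, where $\pm u\in\Sp^i$ is the direction at the vertex. So the equations say that every direction is $\pm e_{i+1}$. There is exactly one solution in $\prod E(Q)$, and it is transverse. \Qed

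\begin{cor}\label{support} Let $X$ be a compact polyhedron and $f=(f_1,\ldots,f_{n-1}):X\to\R^{n-1}$ a continuous map. Let $S$ have weight $N$, and let $Q\in S$. Then $\kappa^*\gamma_S$ vanishes on the set of $z\in C_N(X)$ having no subset $z'$ such that
\begin{equation}\label{pattern}
|z'|=2^{|Q|},\qquad |(f_1,\ldots,f_l)(z')|\le D_l(Q)\quad(1\le l\le n-1).
\end{equation}
\end{cor}

\Proof Extend $f$ by further coordinates to an embedding of $X$ in $\R^m$, with $m$ large. The induced map $C_N(X)\to C_N(\R^m)$ preserves the tautological coverings. It sends the set in question to the complement of the support of $Z_S$. \Qed

\section{Grids and vanishing of classes on packings}

For $Q\in\N^n$ and $1\le l\le n$ we put
$$\rho_l=\prod_{i<l}2^{-Q_i/(n-i)} .$$
So $1\ge\rho_1\ge\cdots\ge\rho_n=\rho(Q)$. By induction on $l$,
\begin{equation}\label{scales}
D_l(Q)=\rho_l^{-(n-l+1)}\prod_{j<l}\rho_j^{-1},\qquad 2^{|Q|}=\prod_{j=1}^n\rho_j^{-1}.
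\end{equation}

We now choose the map $f$ so that its level sets lie mostly along grids of these scales. This is a version of the bend-and-cancel construction of \cite{Gu}.

\begin{pro}\label{vanish} Let $X$ be $B$ or a closed Riemannian $n$-manifold. There is $c>0$ with the following property. If $0<\e\le1$, and $S$ contains an index $Q\in\N^n$ with $\rho(Q)<c\e$, then $\kappa^*\gamma_S$ vanishes on the open set of configurations in $X$ whose mutual distances all exceed $\e$.
\end{pro}

\Proof After a bi-Lipschitz change of metric, $X$ is a finite union of $n$-simplices in some $\R^e$. Fix linear forms $\xi_{l,j}$ on $\R^e$, for $1\le l\le n-1$ and $1\le j\le e$, in general position. We require that for each $l$ the forms $\xi_{l,1},\ldots,\xi_{l,e}$ are a basis. We also require that any choice of one form for each $l$ is linearly independent on the tangent space of every $n$-simplex.

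Let $\rho(Q)<s\le1$. Let $h\le n-1$ be the number of indices $l$ with $\rho_l\ge s$. For $l\le h$, an \emph{$l$-slab} is a set $\{|\xi_{l,j}-t|\le s/4\}$ with $t\in\R$. It is a \emph{grid slab} if $t\in\rho_l\mathbb Z$. The closures of the components of the complement of the grid $l$-slabs are disjoint boxes of diameter at most $C\rho_l$.

On each box that meets $X$ let $f_l$ be $\xi_{l,1}$ plus a constant. Choose the constants so that different boxes have disjoint images, and extend $f_l$ continuously to $X$. A level set $\{f_l=t\}$ then lies in the union of the grid $l$-slabs and at most one \emph{wall}, which is a section of one box by a hyperplane $\{\xi_{l,1}=\mathrm{const}\}$. For $l>h$ put $f_l=0$.

We claim that a set $z'$ satisfying (\ref{pattern}) is covered by at most $CM$ balls of radius $s$, where
$$M=s^{-(n-h)}\prod_{j\le h}\rho_j^{-1}.$$
Choose one $l$-slab for each $l\le h$. By general position, the part of their intersection lying in $X$ and in a ball of radius $R\ge s$ is covered by $C(R/s)^{n-h}$ balls of radius $s$.

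Consider first the points that lie in a grid $l$-slab for every $l\le h$. There are at most $C\prod_{j\le h}\rho_j^{-1}$ choices of these slabs, so these points are covered by $CM$ balls.

Now consider the points $p\in z'$ for which $l$ is the largest number, not exceeding $h$, such that $p$ lies in no grid $l$-slab. There are at most $D_l(Q)$ possible values of $(f_1,\ldots,f_l)(p)$. Fix one. Then $p$ lies in a known box of diameter at most $C\rho_l$. For $j\le l$, it lies in one of a bounded number of $j$-slabs, namely the grid slabs meeting this box and one slab containing the wall of $f_j$. For $l<j\le h$, it lies in one of at most $C\rho_l/\rho_j$ grid slabs. So all these points are covered by at most
$$C\,D_l(Q)\,(\rho_l/s)^{n-h}\prod_{l<j\le h}\frac{\rho_l}{\rho_j}=CM$$
balls, where we used (\ref{scales}). This proves the claim.

By (\ref{scales}) again,
$$M=2^{|Q|}\prod_{j>h}\frac{\rho_j}{s}\le2^{|Q|}\frac{\rho(Q)}s .$$
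Take $s$ to be a small constant times $\e$, and then take $c$ small. The number of balls is less than $|z'|$, so two points of $z'$ are at distance at most $\e$. Corollary \ref{support} finishes the proof. \Qed

\section{Convex bisections}

In this section we fix $0\le i\le n-1$ and put $d=n-i$. Our aim is a map $(\Sp^i)^k\to B$ that is $c2^{-k/d}$-separating.

A body is a compact convex subset of $B$ with nonempty interior. We write $\area K$ for the area of its boundary, $\inr K$ for its inradius, and $w_K(\nu)$ for its width in the direction of a unit vector $\nu$. We use John's theorem and the following standard facts \cite{Sch}.
\begin{itemize}
\item A hyperplane section of $K$ with normal $\nu$ has area at most $\frac12\area K$, and at most $n\vol K/w_K(\nu)$.
\item $\vol K\le\inr K\cdot\area K$.
\item The centroid of $K$ is at distance at least $w_K(\nu)/(n+1)$ from each supporting hyperplane with normal $\nu$.
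\end{itemize}

\begin{lemma}\label{short} For every body $K$ there is a subspace $W\subset\R^n$ of dimension $d-1$ such that every hyperplane section of $K$ with unit normal $\nu\notin W$ has area at most
$$\frac{C(\vol K)^{1-1/d}}{\dist(\nu,W)} .$$
\end{lemma}

\Proof Let $a_1\ge\cdots\ge a_n$ be the semi-axes of the John ellipsoid inscribed in $K$, and let $W$ be spanned by the last $d-1$ axes. Since $a_1\le1$, we have $\vol K\le Ca_{i+1}^d$. Also $w_K(\nu)\ge2a_{i+1}\dist(\nu,W)$. Now apply the first fact above. \Qed

The next lemma is the classical Wronskian argument, used for the same purpose in the theory of subspace designs \cite{GK}. Put $b=n^2$ and $T=d(b+1)$.

\begin{lemma}\label{design} There are subspaces $L_1,\ldots,L_T\subset\R^n$ of dimension $i+1$, and $\delta>0$, with the following property. For every subspace $W$ of dimension $d-1$, all but at most $b$ of the $L_t$ satisfy $\dist(\nu,W)\ge\delta$ for every unit vector $\nu\in L_t$.
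\end{lemma}

\Proof For $d=1$ take $L_t=\R^n$. Otherwise identify $\R^n$ with the polynomials of degree less than $n$, and let $L_t$ consist of those vanishing to order at least $d-1$ at $t$. Then $W\cap L_t\ne0$ exactly when the Wronskian of a basis of $W$ vanishes at $t$. The Wronskian is a nonzero polynomial of degree less than $b$.

Let $\delta_t(W)$ be the minimum of $\dist(\nu,W)$ over the unit sphere of $L_t$. The $(b+1)$-st smallest of the numbers $\delta_t(W)$ is a positive continuous function on the Grassmannian. Take $\delta$ to be its minimum. \Qed

Extend the sequence $L_t$ periodically to all $t\ge1$.

\begin{lemma}\label{areas} Cut $B$ into $2^k$ bodies in $k$ rounds, so that in round $t$ each piece is cut in two by a hyperplane whose normal lies in $L_t$. Then, whatever the hyperplanes are, the sum of the areas of the final pieces is at most $C2^{k/d}$. In particular, some final piece has inradius at least $c2^{-k/d}$.
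\end{lemma}

\Proof Let $A_t$ be the sum of the areas after $t$ rounds. Let $t$ be a multiple of $T$, let $K$ be a piece after $t$ rounds, and let $W$ be given by Lemma \ref{short}. We follow the descendants of $K$ through the next $T$ rounds.

Any round at most doubles their total area. In all but $b$ of these rounds, every normal is at distance at least $\delta$ from $W$. Each cut in such a round is contained in a section of $K$, so it has area at most $C(\vol K)^{1-1/d}$. There are fewer than $2^T$ cuts in all, and $T$ depends only on $n$ and $i$. So after $T$ rounds the descendants of $K$ have total area at most
$$2^b\area K+C(\vol K)^{1-1/d}.$$
Summing over the $2^t$ pieces $K$ and using concavity, we get
$$A_{t+T}\le2^bA_t+C2^{t/d}.$$
Since $2^{T/d}=2^{b+1}$, the numbers $\theta_j=2^{-jT/d}A_{jT}$ satisfy $\theta_{j+1}\le\theta_j/2+C$. So they are bounded. The remaining rounds, fewer than $T$, multiply the area by at most $2^T$.

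The last assertion follows from $\vol B\le A_k\cdot\max\inr K$, where the maximum is over the final pieces. \Qed

Since the positions of the hyperplanes in this lemma are arbitrary, we are free to use them to make the pieces equally thick.

\begin{theorem}\label{block} For every $k\ge0$ there is a $c2^{-k/(n-i)}$-separating map $(\Sp^i)^k\to B$.
\end{theorem}

\Proof Give the set of bodies the metric $\vol(K\triangle K')$, and add one point of volume zero, representing all convex sets with empty interior. Call a function $V$ on this space a \emph{size} if it is continuous, vanishes only at the added point, is nonnegative, and satisfies $V(K)<V(K')$ for bodies $K\subsetneq K'$. For example,
$$V_k(K)=(1+\vol K)\inr K$$
is a size, and it is comparable to the inradius.

We define sizes $V_{k-1},\ldots,V_0$ by backward induction. Suppose that $V_t$ is defined, and identify $\Sp^i$ isometrically with the unit sphere of $L_t$. For a body $K$ and $u\in\Sp^i$ consider
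$$K^+_s=K\cap\{\langle\cdot,u\rangle\ge s\},\qquad K^-_s=K\cap\{\langle\cdot,u\rangle\le s\}.$$
While the hyperplane crosses $K$, the number $V_t(K_s^+)$ decreases strictly from $V_t(K)$ to $0$, and $V_t(K_s^-)$ increases strictly from $0$ to $V_t(K)$. So they are equal for exactly one $s$. By uniqueness, this $s$ depends continuously on $(K,u)$. Let $K^u$ be the corresponding body $K_s^+$. The other half is $K^{-u}$. Put
$$V_{t-1}(K)=\min_{u\in\Sp^i}V_t(K^u).$$

This function is continuous and positive on bodies. It is at most $V_t$, so it extends continuously by zero to the added point. To check strict monotonicity, let $K\subsetneq K'$ and fix $u$. The hyperplane that divides $K$ into $K^{\pm u}$ divides $K'$ into two bodies of size at least $V_t(K^u)$, and at least one of them has strictly larger size. If their sizes differ, then moving the hyperplane to equalise them strictly increases the smaller one. In either case $V_t(K'^u)>V_t(K^u)$. Taking $u$ minimal for $K'$ gives $V_{t-1}(K')>V_{t-1}(K)$. So $V_{t-1}$ is a size.

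For $u=(u_1,\ldots,u_k)\in(\Sp^i)^k$ define
$$K(u)=(\cdots((B^{u_1})^{u_2})\cdots)^{u_k},$$
where the $t$-th cut uses $L_t$ and $V_t$. This body depends continuously on $u$. By the definition of the $V_t$,
\begin{equation}\label{value}V_k(K(u))\ge V_0(B)\quad\mbox{for all }u.\end{equation}

Now cut $B$ in $k$ rounds, each time choosing for the piece $K$ a direction that attains the minimum defining $V_{t-1}(K)$. Both halves then have $V_t$ equal to $V_{t-1}(K)$. So all $2^k$ final pieces have $V_k$ equal to $V_0(B)$. By Lemma \ref{areas} one of them has inradius at least $c2^{-k/d}$, and hence $V_0(B)\ge c2^{-k/d}$. By (\ref{value}), every $K(u)$ has inradius at least $c2^{-k/d}$.

Let $y(u)$ be the centroid of $K(u)$. If $u$ and $u'$ agree before position $j$ and $u_j'=-u_j$, then $K(u)$ and $K(u')$ lie on opposite sides of a hyperplane. Each centroid is at distance at least $c2^{-k/d}$ from it. \Qed

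\begin{cor}\label{tower} For every $Q\in\N^n$ there is a $c\rho(Q)$-separating map $\Pi(Q)\to B$.
\end{cor}

\Proof Let $y_i:(\Sp^i)^{Q_i}\to B$ be $\delta_i$-separating, with $\delta_i=c2^{-Q_i/(n-i)}\le1$. Put $s_0=1/2$ and $s_{i+1}=s_i\delta_i/8$, and let
$$y(u^{(0)},\ldots,u^{(n-1)})=\sum_{i=0}^{n-1}s_iy_i(u^{(i)}).$$
This map takes values in $B$. We have $\sum_{j>i}s_j\le s_i\delta_i/7$. So two points that first become antipodal in the $i$-th group of coordinates have images at distance at least $s_i\delta_i/2\ge s_n$. Finally, $s_n$ is a constant times $\rho(Q)$. \Qed

\section{Packing radii of cohomology classes}

\begin{defin} Let $N\ge2$. The packing radius $r(\omega)$ of a class $\omega\in H^*(\Sigma_N)$ is the supremum of the $\e$ such that $\kappa^*\omega\ne0$ on $P_N(B,\e)$. It is zero if there is no such $\e$.
\end{defin}

So, away from the critical value itself, $\omega$ lies in Gromov's kernel exactly when $\e>r(\omega)$. For $S\subset\N^n$ put
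$$r^+(S)=\min_{Q\in S}\rho(Q),\qquad r^-(S)=\Bigl(\sum_{Q\in S}\rho(Q)^{-n}\Bigr)^{-1/n}.$$
For $S\not\subset\N^n$ put $r^\pm(S)=0$.

\begin{pro}\label{product} If $S\subset\N^n$ has weight $N$, then $x_S$ is carried by $P_N(B,c\,r^-(S))$.
\end{pro}

\Proof The numbers $s_Q=r^-(S)/\rho(Q)$ satisfy $\sum s_Q^n=1$. So $B$ contains balls of radii $cs_Q$ with disjoint interiors. Indeed, cubes whose sides are powers of two can be packed greedily, largest first, into a dyadic cube of at least their total volume.

Rescale the map of Corollary \ref{tower} so that it takes values in the concentric ball of half the radius. The resulting maps are $c\,r^-(S)$-separating. Their images are at mutual distances at least $c\,r^-(S)$, because $s_Q\ge r^-(S)$. Apply Lemma \ref{carry}. \Qed

\begin{theorem}\label{ball} Let $\omega=\sum_{S\in\mathcal S}\gamma_S$ be a nonzero class in $H^*(\Sigma_N)$, with $N\ge2$. Then
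$$c\max_{S\in\mathcal S}r^-(S)\ \le\ r(\omega)\ \le\ C\max_{S\in\mathcal S}r^+(S).$$
If $x_S$ involves $g$ distinct polynomial generators, then $r^+(S)\le(2g)^{1/n}r^-(S)$. In particular, the two bounds differ by a factor of at most $C(\log N)^{1-1/n}$, and $r(\gamma_{\{Q\}})$ is comparable to $\rho(Q)$ for every nonzero $Q\in\N^n$.
\end{theorem}

\Proof For $S\in\mathcal S$ we have $\langle\omega,x_S\rangle=1$, so Proposition \ref{product} gives the lower bound.

If $S\not\subset\N^n$, then $\kappa^*\gamma_S=0$ on $C_N(B)$ by Theorem \ref{basis}. If $S\subset\N^n$ and $Cr^+(S)<\e\le1$, then $\kappa^*\gamma_S=0$ on $P_N(B,\e)$ by Proposition \ref{vanish}. There are no packings for $\e>1$. This gives the upper bound.

The generators involved in $x_S$ correspond to the distinct values of $(Q_1,\ldots,Q_{n-1})$ for $Q\in S$. For a fixed value, $\rho(Q)^{-n}$ is proportional to $2^{Q_0}$, so these terms sum to at most twice the largest. Hence $r^-(S)^{-n}\le2g\,r^+(S)^{-n}$. Finally, $g\le(1+\log N)^{n-1}$. \Qed

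Thus, in every degree, the kernel of $\kappa^*$ on $P_N(B,\e)$ contains the span of the $\gamma_S$ with $r^+(S)<c\e$. It is contained in the span of the $\gamma_S$ with $r^-(S)<C\e$.

\Example Let $N=2^k$ and $0\le i\le n-1$. Let $Q$ have $Q_i=k$ and all other entries zero. The support of $Z_{\{Q\}}$ is the set of configurations whose points have the same first $i$ coordinates. So $\gamma_{\{Q\}}=w_{N-1}^i$, where $w_{N-1}$ is the top Stiefel--Whitney class of the reduced permutation representation. We obtain
$$c\,N^{-1/(n-i)}\le r(w_{N-1}^i)\le C\,N^{-1/(n-i)}.$$
The evident obstruction, that the $N$ balls must fit on a plane of codimension $i$, is therefore the only one up to a constant.

\section{Packings of closed manifolds and asymptotics of ranks}

Let $R(N,\e)$ be the rank of $\kappa^*:H^*(\Sigma_N)\to H^*(P_N(X,\e))$, which is the codimension of Gromov's kernel. Let $R'(N,\e)\ge R(N,\e)$ be the rank of the restriction $H^*(C_N(X))\to H^*(P_N(X,\e))$.

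For real $a,b$ put
$$\Lambda(a,b)=\{Q\in\N^n:\ |Q|\le a,\ \rho(Q)\ge2^{-b}\},$$
$$\Phi(a,b)=\vol\{y\in[0,b]^n:\ y_1+\cdots+y_n\le a\},$$
with $\Phi=0$ if $a$ or $b$ is negative.

\begin{lemma}\label{count} For $L\ge1$ and $a\le L$ we have $|\Lambda(a,b)|=\Phi(a,b)+O(L^{n-1})$, uniformly in $b$. In this range $\Phi$ has Lipschitz constant $O(L^{n-1})$.
\end{lemma}

\Proof The set $\Lambda(a,b)$ consists of the lattice points of a convex polytope of diameter $O(L)$. So its cardinality is the volume of this polytope, up to $O(L^{n-1})$. The substitution $y_l=\sum_{i<l}Q_i/(n-i)$ has determinant $1/n!$. It takes the polytope to
$$\{0\le y_1\le\cdots\le y_n\le b,\ \textstyle\sum y_l\le a\},$$
which has volume $\Phi(a,b)/n!$. The Lipschitz bound holds because the facets have area $O(L^{n-1})$. \Qed

To bound $R'$ on a closed manifold we separate the points in a top cell from the rest, in the spirit of \cite{BCT}.

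\begin{lemma}\label{spine} Let $X$ be $B$ or a closed connected Riemannian $n$-manifold. For $N\ge2$, $L=\log N$ and $\e\le1$,
$$\log R'(N,\e)\le|\Lambda(L,\log(1/\e)+C)|+CL^{n-1}.$$
\end{lemma}

\Proof For $X=B$ this follows from Theorem \ref{basis} and Proposition \ref{vanish}. Let $X$ be closed, and triangulate it. Let $U$ be the union of the open $n$-simplices and of the open $(n-1)$-simplices dual to a spanning tree of the dual graph. Then $U$ is homeomorphic to $\R^n$, and $Y=X\setminus U$ is a subcomplex of dimension at most $n-1$.

Write $\bar H$ for Borel--Moore homology, so that $H^*(C_N(X))\cong\bar H(C_N(X))$. Let $F_j\subset C_N(X)$ be the closed set of configurations with at most $j$ points in $U$. Then
$$F_j\setminus F_{j-1}=C_j(U)\times C_{N-j}(Y).$$
Let $W_j$ be the open subset of $C_j(X)\times C_{N-j}(Y)$ consisting of disjoint pairs. The union map $W_j\to F_j$ is proper, since $W_j$ is a closed subset of a finite covering of $C_N(X)$. It is a homeomorphism over $F_j\setminus F_{j-1}$.

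Let $S\subset\N^n$ have weight $j$, and let $\beta$ run over a basis of $\bar H(C_{N-j}(Y))$. Take the product of $\beta$ with the Poincar\'e dual of $\kappa^*\gamma_S$, restrict it to $W_j$, and push it forward. Call the result $[S,\beta]\in\bar H(F_j)$. By Theorem \ref{basis} and the K\"unneth formula, these classes restrict to a basis of $\bar H(F_j\setminus F_{j-1})$. The exact sequences
$$\bar H(F_{j-1})\to\bar H(F_j)\to\bar H(F_j\setminus F_{j-1})$$
show by induction that the images of all the $[S,\beta]$ span $\bar H(C_N(X))$.

Let $O_j\subset C_j(X)$ be the open set where all distances exceed $\e$. It contains $P_j(X,\e)$. The preimage of $O_N$ in $W_j$ lies in $O_j\times C_{N-j}(Y)$. So by Proposition \ref{vanish}, the class $[S,\beta]$ vanishes on $O_N$ unless $S\subset\Lambda(L,\log(1/\e)+C)$.

It remains to count the $\beta$. Stratify $C_{N-j}(Y)$ by the number of points in each open simplex. There are at most $(N+1)^C$ strata. Each is a product of a bounded number of spaces $C_M(\R^e)$ with $M\le N$ and $e\le n-1$. By Theorem \ref{basis}, each factor has total Betti number at most $2^{(L+1)^{n-1}}$. So there are at most $2^{CL^{n-1}}$ classes $\beta$ for each $S$. \Qed

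\begin{theorem}\label{weyl} Let $X$ be $B$ or a closed connected Riemannian manifold of dimension $n\ge2$. There is $c>0$ such that, uniformly for $N\ge4$ and $0<\e\le cN^{-1/n}$, both $\log R(N,\e)$ and $\log R'(N,\e)$ are equal to
$$\Phi\bigl(\log N,\log(1/\e)\bigr)+O\bigl((\log N)^{n-1}\log\log N\bigr).$$
In particular, if $\e$ is a constant times $N^{-\alpha}$ with $\alpha>1/n$, then
$$\lim_{N\to\infty}\frac{\log R(N,\e)}{(\log N)^n}=\varphi(\alpha)=\frac1{n!}\sum_{j=0}^n(-1)^j\binom nj\max(1-j\alpha,0)^n .$$
\end{theorem}

\Proof The upper bound follows from Lemmas \ref{spine} and \ref{count}.

For the lower bound, embed $B$ in $X$ by a bi-Lipschitz map. By Proposition \ref{product}, there is a constant $A$ such that $x_S$ is carried by $P_N(X,\e)$ whenever $S\subset\N^n$ has weight $N$ and $r^-(S)^{-n}\le2(A\e)^{-n}$. Take $c=1/A$ and $L=\log N$. Let $\Lambda'$ be the set
$$\Lambda\bigl(L-n\log(L+1),\ \log(1/\e)-\log(A(L+1))\bigr)$$
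with the indices $(j,0,\ldots,0)$ removed. It has at most $(L+1)^n$ elements. So every subset $S'\subset\Lambda'$ has weight at most $N$, and satisfies
$$\sum_{Q\in S'}\rho(Q)^{-n}\le(A\e)^{-n}.$$

Complete $S'$ to a set $S$ of weight $N$ by adding indices $(j,0,\ldots,0)$, according to the binary expansion of the missing weight. For such an index $\rho^{-n}=2^j$. So they add at most $N\le(A\e)^{-n}$ to the sum, and $x_S$ is carried. Different subsets $S'$ give different basis elements $x_S$. Hence $\log R(N,\e)\ge|\Lambda'|$, and Lemma \ref{count} gives the lower bound.

Finally, $\Phi(L,\alpha L)=L^n\Phi(1,\alpha)$, and $\Phi(1,\alpha)=\varphi(\alpha)$ by inclusion--exclusion. \Qed

For $\e>CN^{-1/n}$ there are no packings, so the theorem covers all radii outside a window of bounded ratio.

\Example For surfaces, $\varphi(\alpha)=\frac12-(1-\alpha)^2$ on $[\frac12,1]$. In every dimension $\varphi(1/n)=n^{-n}$, and $\varphi(\alpha)=1/n!$ for $\alpha\ge1$.

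\section{Packings of a disc}

In this section $n=2$, and we show that the upper bound of Theorem \ref{ball} is always attained. Put $v_j=q_1^jx$. The classes $x_S$ with $S\subset\N^2$ are the monomials $\prod v_j^{m_j}$, and
\begin{equation}\label{planar}\max_jm_j4^j\le2\,r^+(S)^{-2}.\end{equation}
The class $v_j$ is carried by a wheel of $2^j$ discs, as in \cite{AKM}. A wheel sweeps out a large disc, but at each moment it occupies little of it. We let smaller wheels ride in the empty part. This does not spoil the homology class as long as they come in identical pairs, because the Cartan formula $q_1(ab)=q_1(a)b^2+a^2q_1(b)$ of \cite{CLM} gives
\begin{equation}\label{cartan}q_1(ab^2)=q_1(a)\,b^4 .\end{equation}

\begin{defin} A mobile of rank $0$ is a disc of radius $\e$, and it is called a wheel. A mobile of rank $h\ge1$ is a disc of radius $2^h\e$, labelled either as a wheel or as a pair, which contains the following parts with disjoint interiors:
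\begin{itemize}
\item two wheels of rank $h-1$, side by side on the horizontal diameter, called its halves;
\item finitely many pairs of smaller rank.
\end{itemize}
The whole content must be invariant under the half-turn about the centre. A wheel is maximal if it is not a half of another wheel.
\end{defin}

\begin{lemma}\label{mobile} Suppose that a mobile contains $m_j$ maximal wheels of rank $j$, at any depth and including itself. Then $\prod v_j^{m_j}$ is represented by a family of packings by discs of radius $\e$ inside the mobile. This class is a square for a pair, and it is $v_h$ times a square for a wheel of rank $h$.
\end{lemma}

\Proof We use induction on $h$. For $h=0$ take the centre of the disc.

For $h\ge1$ the half-turn permutes the parts freely. Choose one part from each orbit, and let $M$ be the product of the manifolds parametrising their families. It represents a class $v_{h-1}b^2$. Filling the chosen parts and their images independently gives a family over $M\times M$, with class $(v_{h-1}b^2)^2$. This is the required family for a pair.

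For a wheel we also rotate the whole content rigidly about the centre. This gives a family over $(\Sp^1\times M\times M)/\pm$. By (\ref{cartan}) its class is $q_1(v_{h-1}b^2)=v_hb^4$. \Qed

\begin{pro}\label{fill} There is $c_0>0$ such that, if $m_j4^j\e^2\le c_0$ for all $j$, then $\prod v_j^{m_j}$ is carried by $P_N(B,\e)$, where $N=\sum m_j2^j$.
\end{pro}

\Proof Fix two disjoint squares $\Omega,\Omega'\subset B$ of side $1/2$. Let $J$ be the largest $j$ with $m_j>0$, so that $2^J\e\le\sqrt{c_0}$. Call a mobile \emph{bare} if it, its halves, their halves and so on have no parts other than halves.

We build a system of mobiles in $\Omega$ in steps $j=J,J-1,\ldots,0$. In step $j$ we insert bare pairs of rank $j+1$. They will contain at most $m_j$, and more than $m_j-2^{J+2-j}$, maximal wheels of rank $j$.

Put $\lambda=2^j\e$. Before step $j$, every disc of rank less than $j$ lies in a disc of rank $j$. For $h\ge j$, the number of discs of rank $h$ is at most
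$$\sum_{h'\ge h}m_{h'}2^{h'-h}+\frac{m_{h-1}}2\le\frac{4c_0}{(2^h\e)^2},$$
with $m_{-1}=0$. Let $G$ be the set of points of $\Omega$ at distance more than $10\lambda$ from $\partial\Omega$ and from the boundary circles of all discs of rank at least $j$. In particular, $G$ misses the discs of rank $j$. The neighbourhoods of the circles have total area at most
$$\sum_{h\ge j}\frac{4c_0}{(2^h\e)^2}\cdot C\,2^h\e\,\lambda\le Cc_0 .$$
So $G$ has area at least $1/8$ if $c_0$ is small.

For each disc of rank greater than $j$, consider the map which is the half-turn on this disc and the identity outside it. These maps generate a group $\Gamma$ acting on $G$. We need three properties of this action.
\begin{itemize}
\item An orbit has at most $2^{J+1-j}$ points. Indeed, a point lies in at most $J+1-j$ nested discs, and each of them doubles its orbit.
\item Distinct points of an orbit are more than $10\lambda$ apart. Either a circle separates them, or they are symmetric about the centre of a disc, and this centre lies on the boundaries of its halves.
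\item If two points of $G$ are less than $10\lambda$ apart, then no circle separates them, so $\Gamma$ preserves their distance.
\end{itemize}
It follows that a maximal $\Gamma$-invariant subset of $G$ with mutual distances at least $4\lambda$ comes within $4\lambda$ of every point of $G$. So it has at least $1/(128\pi\lambda^2)$ points. This is at least $m_j$ if $c_0$ is small.

Choose orbits from this set for as long as their total size does not exceed $m_j/2$. Centre a bare pair of rank $j+1$, which has radius $2\lambda$, at each chosen point. The chosen set is $\Gamma$-invariant, so all the enclosing discs remain mobiles. This completes step $j$.

At the end, fewer than $2^{J+2-j}$ wheels of each rank $j\le J$ are missing. Their circumscribed squares have total area at most
$$\sum_{j\le J}2^{J+2-j}\cdot4\cdot4^j\e^2\le32c_0 .$$
So for small $c_0$ they can be placed as disjoint bare wheels in $\Omega'$. Now apply Lemma \ref{mobile} to all the outermost mobiles and take the product of their families. \Qed

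\begin{theorem}\label{plane} Let $n=2$, and let $\omega=\sum_{S\in\mathcal S}\gamma_S$ be a nonzero class in $H^*(\Sigma_N)$, with $N\ge2$. Then, with absolute constants,
$$c\max_{S\in\mathcal S}r^+(S)\ \le\ r(\omega)\ \le\ C\max_{S\in\mathcal S}r^+(S).$$
\end{theorem}

\Proof The upper bound is part of Theorem \ref{ball}. For $S\in\mathcal S$ with $S\subset\N^2$, the inequality (\ref{planar}) and Proposition \ref{fill} show that $x_S$ is carried at radius $c\,r^+(S)$. Since $\langle\omega,x_S\rangle=1$, this gives the lower bound. \Qed

By Theorem \ref{basis}, this determines up to a constant the radius at which each mod $2$ cohomology class of the braid group dies on the space of hard discs.

\end{document}
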